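\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\def\nemp{n_{\emptyset}}
\def\nt{n_{\mathfrak{t}}}
\def\nq{n_{\mathfrak{q}}}
\def\Te{\Delta_{\emptyset}}
\def\Tt{\Delta_{\mathfrak{t}}}
\def\Tq{\Delta_{\mathfrak{q}}}
\def\tri{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{$\Z_2$--Thurston Norm, Heegaard Genus and Complexity of 3--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complexity of a closed, orientable, irreducible 3--manifold is at least its Heegaard genus plus twice the $\Z_2$--Thurston norm of any non-zero class. This bound is attained infinitely often in every positive genus. It determines minimal triangulations for infinite families of Seifert fibred spaces with arbitrarily many exceptional fibres, and of graph manifolds with arbitrarily many JSJ tori.
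\end{abstract}

\subjclass[2020]{57Q15, 57K30, 57K31}
\keywords{3--manifold, minimal triangulation, complexity, Heegaard genus, Seifert fibred space, graph manifold}
\maketitle

\section{Introduction}

The complexity $c(M)$ of a closed, irreducible 3--manifold $M$ is the least number of tetrahedra needed to triangulate it, where triangulations are pseudo-simplicial. Its exact value is known for few infinite families. Jaco, Rubinstein and Tillmann determined it for several families of spherical manifolds \cite{JRT09,JRT11,JRT13}, and, together with Spreer, for further lens spaces and small Seifert fibred spaces \cite{JRST}. Hobkirk and Spreer \cite{HS} recently added the lens spaces $L(3n,1)$. For certain families of Dehn fillings, the complexity is known up to an additive constant \cite{Dehn}.

Most of these results rest on the $\Z_2$--Thurston norm of \cite{JRT13}. For $M$ orientable and $\varphi\in H^1(M;\Z_2)$, this is
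$$\|\varphi\|=\min_S\ \sum_i\max\{0,-\chi(S_i)\},$$
where $S$ ranges over the closed embedded surfaces dual to $\varphi$, orientable or not, and the $S_i$ are the components of $S$.

\subsection{The bound}

Jaco, Rubinstein, Spreer and Tillmann \cite[Theorem 1]{JRST} prove that $c(M)\ge 1+2\|\varphi\|$ for $\varphi\ne0$, and that $c(M)\ge 2+2\|\varphi\|$ unless $M$ is a lens space. This was obtained independently by Nakamura \cite{Nak}, and is, to our knowledge, the strongest bound so far in terms of a single class. We show that the additive constant can be replaced by the Heegaard genus $g(M)$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, orientable, irreducible, connected 3--manifold. Then every non-zero $\varphi\in H^1(M;\Z_2)$ satisfies
$$c(M)\ \ge\ g(M)+2\|\varphi\|.$$
\end{theorem}

Such a manifold has $g(M)\ge 1$, with equality only for lens spaces. So Theorem~\ref{thm:main} contains the earlier bounds, and it is stronger whenever $g(M)\ge3$. The proof does not use them, and it needs no analysis of maximal layered solid tori. We build a Heegaard splitting by walking through a minimal triangulation. The walk produces two spanning trees of an auxiliary graph. These give a partition of its vertices into four sets, and hence four surfaces dual to $\varphi$. The more handles the walk uses, the simpler these surfaces are on average.

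\subsection{Manifolds realising the bound}\label{sec:families}

Let $Y$ be a finite tree. Call the vertices other than leaves \emph{nodes}. Suppose that there is at least one node, and that each node $v$ has valence $n_v\ge4$. Assign integer weights as follows:
\begin{itemize}
\item to each node $v$, a weight $t_v\ge-1$ with $t_v\equiv n_v \pmod 2$;
\item to each edge $a$ ending in a leaf, an odd weight $p_a\ge3$;
\item to each edge $a$ joining two nodes, an even weight $p_a\ge4$.
\end{itemize}
Let $P_v$ be an oriented sphere with one hole for each edge at $v$, and let $M_v=P_v\times S^1$, with fibre $h_v$. On the boundary tori choose curves $s_{v,a}$ projecting homeomorphically to the oriented boundary circles of $P_v$, such that $\sum_a s_{v,a}=t_vh_v$ in $H_1(M_v)$. If $a$ joins $v$ to a leaf, Dehn fill along $p_as_{v,a}+h_v$. If $a$ joins nodes $v$ and $v'$, glue the corresponding tori so that
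$$s_{v',a}=-s_{v,a},\qquad h_{v'}=h_v+p_as_{v,a}.$$
The result is a closed orientable graph manifold $M_Y$.

\begin{theorem}\label{thm:graph}
Suppose that $Y$ has only one node, or that the weights $p_a$ have a common odd prime factor. If $Y$ has $n$ leaves and the sum of all its weights is $w$, then
$$c(M_Y)=w+n-5.$$
Moreover, $g(M_Y)=n-1$, and there is a non-zero class $\varphi$ with $2\|\varphi\|=w-4$.
\end{theorem}

The upper bound comes from a known construction \cite{MP}; see also \cite{CM}. The lower bound $2+2\|\varphi\|$ falls short of it by $n-3$. As far as we know, these are the first infinite families of closed irreducible toroidal manifolds whose complexity has been determined.

\medskip\noindent\textbf{Seifert fibred spaces with many exceptional fibres.}
Trees with one node give
$$c\big(S^2((1,t),(p_1,1),\dots,(p_n,1))\big)=t+p_1+\dots+p_n+n-5$$
for all $n\ge4$, all odd $p_i\ge3$ and all $t\ge-1$ with $t\equiv n\pmod2$. This is the value conjectured by Martelli and Petronio \cite{MP}.

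\medskip\noindent\textbf{Manifolds modelled on $\mathbb H^2\times\R$.}
Take $n\ge5$ odd, $t=-1$ and all $p_i=n$. The Euler number vanishes, and the complexity is $n^2+n-6$.

\medskip\noindent\textbf{Non-geometric manifolds.}
The fibres do not match across the torus given by an edge between two nodes. So each such edge gives a JSJ torus, and any number of JSJ tori occurs.

\medskip
The lens spaces $L(2k,1)$, $k\ge2$, of \cite{JRT09} and the small Seifert fibred spaces $M_{k,m,n}$ of \cite{JRST} realise the bound in genus one and two. Together with Theorem~\ref{thm:graph}, this gives:

\begin{corollary}
For every $g\ge1$, equality holds in Theorem~\ref{thm:main} for infinitely many manifolds of Heegaard genus $g$.
\end{corollary}

\section{Preliminaries}

Theorem~\ref{thm:main} is trivial for $\R P^3$, which has genus one and norm zero. Until the end of \S\ref{sec:proof}, let $M\neq\R P^3$ and $\varphi$ be as in the theorem. Then $M$ contains no projective plane, and every sphere in $M$ separates.

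\subsection{Minimal triangulations}

Let $\tri$ be a minimal triangulation of $M$, with $T=c(M)$ tetrahedra. A face has three \emph{sides}, and it has a \emph{repeated edge} if two of these are the same edge of $\tri$. Since $H^1(M;\Z_2)\ne0$ and $M\ne\R P^3$, the following facts apply.
\begin{enumerate}
\item[(F1)] $\tri$ is 0--efficient and has one vertex \cite[Theorem 6.1]{JR}. Hence it has $T+1$ edges.
\item[(F2)] No face is a cone or a dunce hat; that is, no face has a boundary word $yy^{-1}x$. See \cite[Corollary 5.4]{JR} and \cite[Lemma 7]{JRT09}.
\item[(F3)] If no face has a repeated edge, then every edge has degree at least four.
\end{enumerate}
For (F3), an edge of degree at most three forces $M=L(4,1)$ or the presence of a layered solid torus \cite[Propositions 8 and 9]{JRT09}. In the first case $\tri$ has only two edges. In the second, some face is a M\"obius band.

Four distinct tetrahedra around an edge of degree four form an octahedron, possibly with identifications on its boundary. A \emph{4--4 flip} replaces this edge by another diagonal of the octahedron, and gives another minimal triangulation.

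The edges of auxiliary graphs are called \emph{arcs}. A \emph{bridge} is an arc that lies on no cycle.

\subsection{Heegaard splittings from sets of edges}

We will \emph{buy} certain edges of $\tri$. The set of \emph{known} edges is the smallest set that contains the bought edges and obeys this rule: if two sides of a face are known, then so is the third. A face or tetrahedron is known if all its edges are. A tetrahedron is known as soon as one of its faces and one of its other three edges are known. We never buy an edge that is already known.

The next lemma is a standard handle cancellation; compare \cite{Ben}.

\begin{lemma}\label{lem:genus}
If all edges are known after $k$ purchases, then $g(M)\le k$.
\end{lemma}

\begin{proof}
List the edges $e_1,e_2,\dots$ that were not bought so that $e_i$ is a side of a face $F_i$ whose other two sides are bought or earlier in the list. The union of the 1--skeleton and the $F_i$ collapses onto the $k$ bought edges. Its regular neighbourhood is therefore a handlebody of genus $k$. The complement is a regular neighbourhood of a subgraph of the dual graph, and has connected boundary. So it is also a handlebody.
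\end{proof}

\subsection{Colouring of edges}

We use the colouring of \cite{JRT09} with the notation of \cite{JRST}. Each edge is a loop, and is \emph{even} or \emph{odd} according to the value of $\varphi$ on it. A face is \emph{even} if all its sides are even. Otherwise it has exactly one even side and is called \emph{odd}. The even edges of a tetrahedron are two opposite edges (type $\Tq$), the sides of one face (type $\Tt$), or all six edges (type $\Te$). The numbers of tetrahedra of these types are $\nq$, $\nt$ and $\nemp$.

\section{Clusters of even edges}

\subsection{The cluster graph}

A \emph{cluster} is a class of even edges under the equivalence relation generated by lying in a common even face. A $\Tq$--tetrahedron has two \emph{halves}, each consisting of one of its two even edges and the two faces meeting there. Each face, each half, and each tetrahedron of type $\Tt$ or $\Te$ has all its even edges in one cluster, and is said to belong to that cluster. Since $M$ is connected and $\varphi\ne0$, every cluster has an odd face.

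A $\Tq$--tetrahedron is a \emph{loop} if its halves belong to the same cluster, and a \emph{connector} otherwise. Let $G$ be the graph whose vertices are the clusters and whose arcs are the connectors. It is connected because the dual graph of $\tri$ is. Write $V$ and $E$ for its numbers of vertices and arcs.

For a cluster $C$, let $\ell_C$ be the number of its loops, and let $\nt(C)$ and $\nemp(C)$ count its tetrahedra of types $\Tt$ and $\Te$. Put
$$\tau_C=\nt(C)+\nemp(C),\qquad r_C=|C|-\tfrac12\nt(C)-\nemp(C).$$
Let $\ell$, $\tau$ and $r$ be the sums over all clusters. Then
\begin{equation}\label{eq:T}
T=\tau+\ell+E.
\end{equation}

\begin{lemma}\label{lem:bridge}
If a connector $\sigma$ is a bridge of $G$, then the two faces $F,F'$ of a half of $\sigma$ contain the same edges.
\end{lemma}

\begin{proof}
Suppose $F\ne F'$. Consider the component of $G-\sigma$ to which this half belongs. The oriented tetrahedra having all their even edges in this component form a 3--chain with boundary $\pm F\pm F'$. Hence $\partial F=\pm\partial F'$ as integral chains. By (F2), every edge of a face has non-zero coefficient in its boundary.
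\end{proof}

\subsection{The fundamental equation}

We raise the weights of some even edges from zero to two. This device is used in \cite[\S\S3--4]{JRST}, where octagons are allowed, and in \cite{Nak}. We apply it to whole clusters. For a set $I$ of clusters, let $E(I)$ be the number of connectors with both halves in $I$.

\begin{lemma}\label{lem:surface}
For every set $I$ of clusters there is a surface $S_I$ dual to $\varphi$ with
$$\|\varphi\|\ \le\ -\chi(S_I)\ =\ r-1-2\sum_{C\in I}(r_C-\ell_C)+2E(I).$$
\end{lemma}

\begin{proof}
Give weight 1 to the odd edges, weight 2 to the edges of the clusters in $I$, and weight 0 to the rest. These weights determine normal arcs in each face. In a tetrahedron $\sigma$ the arcs bound the discs listed below. Here $\kappa(\sigma)$ is half the number of arcs in $\partial\sigma$ minus the number of discs.
\begin{center}
\begin{tabular}{llc}
tetrahedron & discs & $\kappa$\\ \hline
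$\Tq$, no half in $I$ & one quadrilateral & $1$\\
$\Tq$, one half in $I$ & two triangles & $1$\\
$\Tq$, both halves in $I$ & one octagon & $3$\\
$\Tt$, not in $I$ & one triangle & $1/2$\\
$\Tt$, in $I$ & three triangles & $3/2$\\
$\Te$, not in $I$ & none & $0$\\
$\Te$, in $I$ & four triangles & $2$
\end{tabular}
\end{center}
The discs form an embedded surface $S_I$ dual to $\varphi$, and $\chi(S_I)$ is the total edge weight minus $\sum\kappa(\sigma)$. There are $T+1-\sum_C|C|$ odd edges, so
$$\chi(S_\emptyset)=T+1-\sum_C|C|-\nq-\tfrac12\nt=1-r.$$
By the table, $\chi(S_I)-\chi(S_\emptyset)$ is $2\sum_{C\in I}r_C$ minus twice the number of octagons. This gives the equation.

Every component of $S_I$ meets an odd edge. Otherwise it would consist of triangles only, and so be the vertex link, which meets every edge. It meets this odd edge exactly once, so it is non-separating and is not a sphere. There are no projective planes either, and the inequality follows.
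\end{proof}

\subsection{Blocks and junctions}

Let $\Lambda_C$ be the following graph. Its vertices are the halves and the tetrahedra of types $\Tt$ and $\Te$ that belong to $C$. Its arcs are the faces that belong to $C$. Going once around an edge $e\in C$ gives a closed walk $z_e$ in $\Lambda_C$, which uses each face as often as $e$ is a side of it. These walks cover $\Lambda_C$, so $\Lambda_C$ is connected by the definition of a cluster.

The even faces and their endpoints form a subgraph, whose components we call \emph{blocks}. The $\Tt$--tetrahedra have valence one in this subgraph. Let $b_C$ be the number of blocks. The odd faces and their endpoints form a subgraph $\Gamma_C$, in which $\Tt$--tetrahedra have valence three and halves have valence two.

\begin{lemma}\label{lem:open}
If one edge of $C$ is known, then at most $b_C+\nemp(C)$ purchases make all edges of $C$ known.
\end{lemma}

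\begin{proof}
Build a known subcomplex $K$, starting from the given edge. Choose an even face that has an edge in $K$ and lies in a block not yet treated, and add it to $K$. Then add the $\Te$--tetrahedra of this block one at a time, each along a face already in $K$. Repeat until all blocks are treated. Each addition needs at most one purchase.
\end{proof}

\begin{lemma}\label{lem:junction}
The $\Tt$--tetrahedra of $C$ can be partitioned into $j_C\ge b_C+r_C-1$ sets so that identifying each set to a single vertex turns $\Gamma_C$ into a connected graph $\Gamma_C^*$ without bridges.
\end{lemma}

We call these sets \emph{junctions}.

\begin{proof}
If $C$ has no even face, then $C$ is one edge, $\Gamma_C$ is a circle and $b_C+r_C-1=0$. So assume otherwise. We first find a set $R$ of at least $r_C-1$ even faces of $\Tt$--tetrahedra of $C$ such that
\begin{itemize}
\item[($*$)] the mod 2 boundary of each non-empty subset of $R$ contains at least two edges.
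\end{itemize}

Let $B$ be a block with $a$ tetrahedra of type $\Te$ and $k$ of type $\Tt$. It has $2a+k/2$ arcs. Call an edge \emph{interior} to $B$ if it is surrounded by $\Te$--tetrahedra of $B$, and let $\iota_B$ be the number of such edges. Attaching their dual 2--cells to $B$ gives a connected subcomplex $W$ of the dual 2--skeleton, with $\chi(W)=\iota_B-a+k/2$. The complement of $W$ is connected, since the complement of the dual 2--skeleton is a dense open ball. Spheres separate, so a sphere in the boundary of a regular neighbourhood of $W$ must be the whole boundary. Hence $\chi(W)\le1$, that is,
\begin{equation}\label{eq:int}
\iota_B\le a-k/2+1.
\end{equation}

Take $k$ disjoint triangles, one for the even face of each $\Tt$--tetrahedron of $B$. Pair their sides by rotating about each side through the $\Te$--tetrahedra of $B$, if any, until the next $\Tt$--tetrahedron is reached. This gives a closed surface $\partial B$, whose edges represent all the non-interior even edges of $B$. Orient each triangle as part of the boundary of its $\Tt$--tetrahedron. Then paired sides have opposite orientations. By (F2), no two sides of one triangle are paired.

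Fix an edge $e_0\in C$ that lies in an odd face. Order the blocks so that each contains $e_0$ or an even edge of an earlier block. Such an edge is not interior. List all the triangles, block by block and component by component. Start each block with a triangle containing such an edge. Within a component, let each triangle after the first be adjacent to an earlier one.

An edge of a triangle is \emph{new} if it is not $e_0$ and lies in no earlier triangle. Let $R$ consist of the triangles that have three distinct edges, at least two of them new. These are distinct faces of $\tri$. Property ($*$) follows by considering the last member of a subset.

Let $R_B$ be the part of $R$ coming from $B$, and let $\nu_B$ be the total number of new edges in triangles of $\partial B$. A triangle with a side that is not new has two new edges if it is in $R$, and at most one otherwise. The first triangle of a component can exceed this allowance by at most one, and does not exceed it in the first component of $\partial B$. The last triangle of a component is different from the first and has no new edge. Therefore $\nu_B\le k+|R_B|-1$. With \eqref{eq:int}, this gives $\nu_B+\iota_B-a-k/2\le|R_B|$. Since $|C|=1+\sum_B(\nu_B+\iota_B)$, summing over the blocks gives $r_C-1\le|R|$.

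For $\psi\colon C\to\Z_2$, the mod 2 cycle $\sum\psi(e)z_e$ contains a face $F$ exactly when $\psi(\partial F)=1$, where $\psi$ is taken to be zero on odd edges. By ($*$), the boundaries of the faces in $R$, together with any one edge $e\in C$, are linearly independent over $\Z_2$. So each face in $R$ lies on a cycle containing no other member of $R$, and hence $\Lambda_C-R$ is connected. Likewise, choosing $\psi$ with $\psi(e)=1$ and vanishing on these boundaries shows that each odd face at $e$ lies on a cycle of $\Lambda_C-R$.

Each member of $R$ ends at a vertex of valence one in its block. Deleting $R$ therefore splits the blocks into $b_C+|R|$ components. Each of these contains a $\Tt$--tetrahedron, since $\Lambda_C-R$ is connected. Let the $\Tt$--tetrahedra in each component form a junction. Then $\Gamma_C^*$ is obtained from $\Lambda_C-R$ by contracting these components, so it is connected and has no bridge.
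\end{proof}

\section{Heegaard genus and norm}\label{sec:proof}

This section proves Theorem~\ref{thm:main}. We first obtain the bound up to an error of one, and then remove the error.

\subsection{Walking through the triangulation}

Fix junctions for every cluster as in Lemma~\ref{lem:junction}. During a \emph{walk}, clusters become \emph{open} and connectors become \emph{used}. To open a cluster that contains a known edge, we apply Lemma~\ref{lem:open}. From then on, as soon as a junction of this cluster contains a known tetrahedron, we make its other tetrahedra known by buying at most one odd edge in each. Over the whole walk, the number of these two kinds of purchases for a cluster $C$ is at most
\begin{equation}\label{eq:cluster}
b_C+\nemp(C)+\nt(C)-j_C\ \le\ \tau_C-r_C+1.
\end{equation}

To start the walk, choose a cluster, buy one of its edges, open it, and buy an odd edge of one of its odd faces. This makes that face known, and takes at most two purchases beyond those in \eqref{eq:cluster}.

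At any stage, let $G'$ be $G$ with the used connectors deleted. An unused connector is \emph{accessible from} an open cluster $C$ if it has a half in $C$ with a known face. A \emph{step} consists of the following. Choose an accessible connector $\sigma$ that is known or is not a bridge of $G'$. If $\sigma$ is not known, make it known by buying the even edge of its other half. Declare $\sigma$ used, and open the cluster of that half if it is not yet open. Thus every open cluster has a known odd face.

\begin{lemma}\label{lem:two}
If an open cluster $C$ meets an unused connector, then either a known connector is accessible from $C$, or at least two connectors are accessible from $C$.
\end{lemma}

\begin{proof}
Suppose that the first alternative fails. Then the half in $C$ of an unused connector has an unknown face, so $\Gamma_C^*$ has both known and unknown arcs. All edges of $C$ are known, so a loop or $\Tt$--tetrahedron of $C$ with a known odd face is known. Hence known and unknown arcs can meet only at halves of unused connectors. They meet at one such half because $\Gamma_C^*$ is connected. If there were no second one, the two arcs at this half would be bridges.
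\end{proof}

\begin{lemma}\label{lem:step}
If there is an unused connector, then a step is possible.
\end{lemma}

\begin{proof}
Suppose not. Then every accessible connector is unknown and is a bridge of $G'$. Since $G$ is connected, some open cluster meets an unused connector. By Lemma~\ref{lem:two}, two connectors are accessible from each such cluster.

Choose $\sigma$ accessible from $C$ so that the component $Z$ of $G'-\sigma$ containing the other end of $\sigma$ has as few vertices as possible. If $Z$ contained an open cluster, one of the two bridges accessible from it would lead away from $C$ and cut off a proper subset of $Z$. So $Z$ contains no open cluster. Then no used connector meets $Z$, and $\sigma$ is a bridge of $G$. By Lemma~\ref{lem:bridge}, both faces of its half in $C$ are known. So $\sigma$ is known, a contradiction.
\end{proof}

The walk therefore ends with all connectors used and all clusters open. Known and unknown arcs then meet nowhere in $\Gamma_C^*$, so all edges of $\tri$ are known.

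Let $\cO$ be the set of connectors whose use opened a cluster. Let $\cB$ be the set of connectors that were bridges of $G'$ when they were used. Clearly $\cO$ is a spanning tree of $G$. So is $\cB$: it has $V-1$ members, since $G'$ goes from one component to $V$, and it contains no cycle, since the first arc of a cycle to be used is not a bridge.

A connector in $\cB$ was known when it was chosen. So was a connector outside $\cO$, because both its even edges and one of its faces were known. Lemma~\ref{lem:genus} and \eqref{eq:cluster} now give
\begin{equation}\label{eq:g}
g(M)\ \le\ 2+\tau-r+V+|\cO\setminus\cB|.
\end{equation}

\subsection{Four surfaces}

Colour the vertices of each of the trees $\cO$ and $\cB$ with two colours, so that adjacent vertices differ. The pairs of colours partition the clusters into four possibly empty sets $I_1,\dots,I_4$. (A partition of compression discs into two families, by a co-orientation, plays a similar role in \cite{HS}.) No connector in $\cO\cup\cB$ has both ends in the same set, so
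\begin{equation}\label{eq:mono}
\sum_iE(I_i)\ \le\ E-(V-1)-|\cO\setminus\cB|.
\end{equation}
Lemma~\ref{lem:surface} gives
\begin{equation}\label{eq:norm}
2\|\varphi\|\ \le\ -\frac12\sum_i\chi(S_{I_i})\ =\ r-2+\ell+\sum_iE(I_i).
\end{equation}
Combining \eqref{eq:g}, \eqref{eq:mono} and \eqref{eq:norm} with \eqref{eq:T}, we obtain
$$g(M)+2\|\varphi\|\ \le\ \tau+\ell+E+1\ =\ T+1.$$

\subsection{Equality is impossible}

Suppose that $g(M)+2\|\varphi\|=T+1$. Then \eqref{eq:cluster}--\eqref{eq:norm} are equalities for every minimal triangulation, every choice of junctions and every walk. In particular, every purchase we allowed for is needed, and $-\chi(S_{I_i})=\|\varphi\|$ for each $i$.

\medskip\noindent\textbf{Choice of triangulation.}
Suppose that a face $F$ has a repeated edge $y$. Buying $y$ makes $F$ known. If $F$ is odd, this starts a walk with one purchase instead of two. If $F$ is even, we start from $y$ and add $F$ first in Lemma~\ref{lem:open}, which also saves a purchase. Hence no minimal triangulation of $M$ has a face with a repeated edge.

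By (F3), all edges have degree at least four. Also, no two faces of one tetrahedron are glued together. Such a gluing would carry their common edge either to itself, giving degree one, or to another side of the second face, giving a repeated edge.

Choose $\tri$ to minimise $\nt$ among minimal triangulations.

\medskip\noindent\textbf{Choice of walk.}
Let $C$ be a cluster such that $G-C$ is connected or empty; for instance, a leaf of a spanning tree. Let $d\ge0$ be the number of connectors at $C$. Any two of them lie on a cycle whose other arcs are in $G-C$. By Lemma~\ref{lem:two}, we may therefore start at $C$ and use these $d$ connectors first, each when it is accessible from $C$. Only the last of them can lie in $\cB$.

Every neighbour of $C$ is then joined to $C$ by an arc of $\cO$. Let $I_1\ni C$ and $I_2$ be the two sets having the same $\cO$--colour as $C$. Neither contains a neighbour of $C$. Applying Lemma~\ref{lem:surface} to $I_1\setminus\{C\}$ and to $I_2\cup\{C\}$ gives $\|\varphi\|\le\|\varphi\|\pm2(r_C-\ell_C)$, so
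\begin{equation}\label{eq:rl}
\ell_C=r_C.
\end{equation}
Moreover, equality in \eqref{eq:mono} forces every connector at $C$ to lie in $\cO\cup\cB$. Hence all but the last lie in $\cO\setminus\cB$, and each of those needs a purchase.

\medskip\noindent\textbf{The shape of $C$.}
Write $b=b_C$ and $a=\nemp(C)$. Every addition to $K$ in Lemma~\ref{lem:open} needs a purchase, and no face has a repeated edge. So each of the $b$ faces is attached along one edge and brings two further edges. Each of the $a$ tetrahedra is attached along one face and brings three further edges and three further faces. Thus
$$|C|=1+2b+3a,\qquad \nt(C)=2b+2a,\qquad r_C=1+b+a.$$

We claim that $\Gamma_C$ is connected and has no bridge. At each stage, form a graph with a vertex for each normal direction of a face of $K$ that does not point into a tetrahedron of $K$, and an arc for each gap of $K$ around an edge. The initial edge gives a circle. Adding a face replaces a segment of an arc by two parallel arcs. Adding a tetrahedron replaces a trivalent vertex by a triangle. Both operations keep the graph connected and free of bridges. The final graph is homeomorphic to $\Gamma_C$, which proves the claim.

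We may therefore take the junctions of $C$ to be single tetrahedra, and we choose the walk above with these junctions. Then $j_C=2b+2a$, whereas equality in \eqref{eq:cluster} requires $j_C=2b+a$. Hence $a=0$, and \eqref{eq:rl} gives $\ell_C=b+1$.

\medskip\noindent\textbf{The position of the connectors.}
Cut $\Gamma_C$ at the halves of the $d$ connectors, and call the components \emph{pieces}. All arcs in a piece become known at the same time. So do two pieces that contain the two halves of a loop.

Suppose $d\ge1$. The cuts create $2d$ ends. Each piece has at least two ends, since $\Gamma_C$ is connected and has no bridge. So there are at most $d$ pieces. One piece is known at the start. Each of the first $d-1$ connectors is unknown when chosen, so its use makes a further piece known. It follows that there are exactly $d$ pieces, that each has two ends, and that they become known one at a time. In particular, \emph{the two halves of any loop of $C$ lie in the same piece}.

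Next, \emph{there is an edge $e_0\in C$ such that no other edge of $C$ lies in a connector}. To see this, glue $b$ abstract triangles along edges as in the construction of $K$. This gives a simplicial complex with edge set $C$. Given distinct $e,e'\in C$, choose a vertex of this complex lying on $e$ but not on $e'$. The set $\Psi$ of edges at this vertex meets each triangle in zero or two edges. So $\sum_{f\in\Psi}z_f$ is a mod 2 cycle in $\Gamma_C$ that contains all odd faces at $e$ and none at $e'$. A mod 2 cycle contains both ends of a piece or neither. Hence the faces at the two ends of a piece have the same even edge. So do the two faces at a cut, and the assertion follows because $\Gamma_C$ is connected.

Both italicised statements are trivial if $d=0$.

\medskip\noindent\textbf{The contradiction.}
If $b=0$, then $\Gamma_C$ is a circle and $C$ has exactly one loop. Its halves lie in one piece, so they are adjacent. Two faces of this tetrahedron are then glued together, which we have excluded.

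So $b\ge1$. The $2b$ edges of $C\setminus\{e_0\}$ have total degree at least $8b$. The $\Tt$--tetrahedra contribute at most $6b-2$ to this total, and the loops at most $2b+2$. Hence all these edges have degree four, while $e_0$ lies in exactly one even face and in no loop.

If $b\ge2$, then some edge $x\ne e_0$ lies in two even faces. It is surrounded by four distinct $\Tt$--tetrahedra. In this octahedron, the two vertices not on the even faces meet only odd edges. The 4--4 flip to the diagonal joining them gives four $\Tq$--tetrahedra. This contradicts the choice of $\tri$.

If $b=1$, then $C=\{e_0,x,y\}$ has two loops. Around $x$ there are two $\Tt$--tetrahedra followed by two halves of loops. These halves are adjacent, so they belong to different loops. Hence $y$ is opposite $x$ in both loops. The four tetrahedra are distinct, and two consecutive edges on the equator of their octahedron are equal to $y$. One of the two 4--4 flips creates a face containing both. This is a face with a repeated edge in a minimal triangulation, which is again a contradiction.

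Therefore $g(M)+2\|\varphi\|\le T$, and Theorem~\ref{thm:main} is proved.\qed

\section{Examples}

This section proves Theorem~\ref{thm:graph}. Let $M=M_Y$ be as in \S\ref{sec:families}. After the Dehn fillings, each $M_v$ fibres over a hyperbolic orbifold, so it is irreducible with incompressible boundary. Hence $M$ is irreducible, and $M\ne\R P^3$. By the parity conditions on the weights, there is a class $\varphi\in H^1(M;\Z_2)$ with value 1 on every $h_v$ and every $s_{v,a}$. We show that
\begin{equation}\label{eq:three}
c(M)\le w+n-5,\qquad g(M)\ge n-1,\qquad 2\|\varphi\|\ge w-4.
\end{equation}
Theorem~\ref{thm:main} then forces equality in all three.

Let $m$ be the number of edges of $Y$ joining two nodes. There are $m+1$ nodes, and $\sum n_v=n+2m$. We omit subscripts where they are clear.

\subsection{The triangulations}

The construction is dual to the assembling of bricks in \cite{MP}. A two-triangle torus is described by the slopes of its three edges, and layering a tetrahedron on an edge flips that edge \cite{JRlayered}. Root $Y$ at a leaf and work towards the root. We arrange that each boundary torus of $M_v$ has the edges $\{h,s,s+h\}$.

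For an edge of $Y$ ending in a leaf, the meridian $ps+h$ meets these edges $p$, $1$ and $p-1$ times. We use the layered solid torus $\mathbf T(1,p-1,p)$, which has $p-2$ tetrahedra. For an edge joining $v$ to $v'$, the triple for $v'$ reads $\{h+ps,\,s,\,h+(p-1)s\}$ in the basis for $v$. So $p-1$ layerings lead from one triple to the other.

For a node $v$, take a triangulated $n_v$--gon $D$ with its vertices numbered cyclically. Use this order to divide each prism of $D\times I$ into three tetrahedra, and glue the top to the bottom. The boundary of $D\times S^1$ consists of $n_v$ annuli of two triangles each. Let $u_1,\dots,u_{n_v}$ be the oriented sides of $D$. The diagonals of the annuli are $u_i+h$ for $i<n_v$, and $u_{n_v}-h$.

To each of the first $n_v-1$ annuli, attach along its boundary torus the manifold already built for the corresponding branch of $Y$, with $s=u_i$. The polygon with an annulus attached along each of these sides is a copy of $P_v$. So the result is the union of $M_v$ with these branches, and its boundary has the edges $\{h,u_{n_v}-h,u_{n_v}\}$. On this torus $s=u_{n_v}+t_vh$, so $t_v+1$ layerings give $\{h,s,s+h\}$.

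Finally, attach the solid torus of the root. The total number of tetrahedra is
$$\sum_v\big(3(n_v-2)+t_v+1\big)+\sum_ap_a-2n-m=w+n-5.$$

\subsection{The genus}

Boileau and Zieschang \cite[Theorem 1.1]{BZ} show that a Seifert fibred space over $S^2$ with $n\ge4$ exceptional fibres, none of multiplicity two, has Heegaard genus $n-1$. This covers trees with one node.

Now suppose that a prime $q$ divides every $p_a$. The quotient of $H_1(M;\Z_q)$ by the fibres has one generator for each of the $n+m$ edges of $Y$, and one relation for each of the $m+1$ nodes. Hence $g(M)\ge\dim H_1(M;\Z_q)\ge n-1$.

\subsection{The norm}

\noindent\textbf{Horizontal position.}
This step follows the approach of Frohman \cite{Fro}. Choose a one-vertex graph as a spine of each $P_v$. Its preimage in $M_v$ consists of one fibre and some annuli. Among the surfaces $F$ dual to $\varphi$ that realise the norm and contain no spheres, minimise first the number of intersections with these fibres, and then the number of circles of intersection with the annuli.

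An inessential circle in an annulus could be removed by surgery along an innermost disc, discarding any spheres. An arc with both ends on one side could then be removed by an isotopy along an outermost disc. Since $\varphi(h_v)=1$, the intersection with each annulus therefore consists of an odd number $\lambda_v$ of spanning arcs. Identifying $M_v$ with a regular neighbourhood of the preimage of the spine, we may assume that $F\cap M_v$ is a $\lambda_v$--fold cover of $P_v$. Thus
$$-\chi(F\cap M_v)=\lambda_v(n_v-2).$$

Give the curve $\lambda s+\mu h$ the \emph{slope} $\mu/\lambda$. On the torus corresponding to $a$, the oriented boundary of $F\cap M_v$ has class $\lambda_vs_{v,a}+\mu_{v,a}h_v$, with $\mu_{v,a}$ odd. Put $x_{v,a}=\mu_{v,a}/\lambda_v$. These classes sum to zero in $H_1(M_v)$, so
\begin{equation}\label{eq:slopes}
\sum_ax_{v,a}=-t_v.
\end{equation}
The rest of $M$ consists of one piece $N_a$ for each edge $a$ of $Y$. This is a solid torus if $a$ ends in a leaf, and $T^2\times I$ otherwise.

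\medskip\noindent\textbf{Distances between slopes.}
Consider the slopes with odd numerator and denominator, and join two of them if their curves have intersection number two. Let $\dist$ be the path metric of this graph. Adjacent slopes with denominators $\lambda,\lambda'$ differ by $2/(\lambda\lambda')\le2$, and their reciprocals also differ by at most two. Hence
$$\dist(x,1)\ge|1-x|/2,\qquad \dist(1,1/k)=(k-1)/2\quad\text{for odd }k\ge1.$$

A slope $x=\mu/\lambda\in(0,1)$ has $\lambda\ge3$. All its neighbours lie in $(0,1]$, because two slopes separated by an integer differ by at least $1/\lambda+1/\lambda'$. One neighbour has smaller denominator: the equation $\mu\lambda'-\lambda\mu'=\pm2$ has two solutions with $0<\lambda'<\lambda$, and one of them has $\lambda'$ and $\mu'$ odd. So $\dist(x,1)\le(\lambda-1)/2$. By the symmetries $x\mapsto-x$ and $x\mapsto x+2$, the graph is connected.

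Define $\epsilon(x)=-\dist(x,1)$ for $x\in(0,1)$, and $\epsilon(x)=\dist(x,1)$ otherwise. Every path leaving $(0,1)$ passes through $1$, so $\epsilon$ is 1--Lipschitz.

\medskip\noindent\textbf{The pieces $N_a$.}
We use the level set argument of Bredon and Wood \cite{BW}. Suppose $N_a=T^2\times I$, and put $F$ in Morse position. Each regular level contains an odd number of essential curves, whose slope is a vertex of our graph. The slope can change only at a saddle whose band joins opposite sides of one curve, and it then changes to an adjacent slope. Such a saddle gives a M\"obius band with a hole, whose boundary curves are essential in $N_a$. Removing these subsurfaces leaves no component of positive Euler characteristic. So $-\chi(F\cap N_a)$ is at least the distance between the two boundary slopes.

Let these slopes be $x$ in the basis for $v$ and $x'$ in the basis for $v'$. In the basis for $v$, the second slope is $y$, where $1/y=p-1/x'$. The value $x'=1$ corresponds to $z=1/(p-1)$, and $\epsilon(z)=-(p-2)/2$. We claim that $\epsilon(y)\le\epsilon(z)-\epsilon(x')$. For $x'\in(0,1)$ this is the Lipschitz property. Otherwise $0<y\le z$. The slope $1$ for $v$ lies in $(0,1)$ in the basis for $v'$, so every path from $1$ to $y$ passes through $z$, and the claim holds with equality. Therefore
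\begin{equation}\label{eq:product}
-\chi(F\cap N_a)\ \ge\ \epsilon(x)-\epsilon(y)\ \ge\ \epsilon(x)+\epsilon(x')+(p-2)/2.
\end{equation}

Now let $N_a$ be a solid torus, and let $F$ meet its boundary in $j$ curves of slope $x$. If $x=1/p$, then $-\chi(F\cap N_a)\ge-j$. Otherwise make $F$ transverse to the core, and consider the slope-changing saddles outside the last level of meridional slope. All but the innermost give subsurfaces whose boundary curves are essential in $N_a$. So $-\chi(F\cap N_a)\ge\dist(x,1/p)-1$.

For any boundary torus of $M_v$ meeting $F$ in $j$ curves of slope $x$, put $\eta_{v,a}=\epsilon(x)-(j-1)$ if $x\in(0,1)$, and $\eta_{v,a}=\epsilon(x)$ otherwise. Since $\dist(x,1/p)\ge\epsilon(x)+(p-1)/2$, both cases for the solid torus give
\begin{equation}\label{eq:solid}
-\chi(F\cap N_a)\ \ge\ \eta_{v,a}+(p-3)/2.
\end{equation}

\medskip\noindent\textbf{The contribution of a node.}
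Fix $v$ and write $\lambda=\lambda_v$. If $x=x_{v,a}\notin(0,1)$, then $\eta_{v,a}\ge(1-x)/2$. If $x\in(0,1)$, then $x\ge1/\lambda$ and $x$ has denominator $\lambda/j\ge3$. In this case
$$\eta_{v,a}\ \ge\ -\frac{\lambda/j-1}{2}-(j-1)\ \ge\ -\frac{\lambda-1}{2}\ \ge\ \frac{1-x}{2}-(\lambda-1)\frac{\lambda+1}{2\lambda}.$$
Let $k$ be the number of slopes at $v$ lying in $(0,1)$. We claim that $k(\lambda+1)/(2\lambda)\le n_v-2$. If $0<k<n_v$, then $\lambda\ge3$, and $\frac23(n_v-1)\le n_v-2$ because $n_v\ge4$. If $k=n_v$, then \eqref{eq:slopes} forces $t_v=-1$ and $\lambda\ge n_v$. Then $n_v$ is odd, so $\lambda\ge n_v\ge5$, and $\frac35n_v\le n_v-2$. This proves the claim. With \eqref{eq:slopes}, we obtain
\begin{equation}\label{eq:node}
-\chi(F\cap M_v)+\sum_a\eta_{v,a}\ \ge\ n_v-2+\frac{n_v+t_v}{2}.
\end{equation}

Add \eqref{eq:product}, \eqref{eq:solid} and \eqref{eq:node} over all edges and nodes of $Y$, using $\epsilon(x_{v,a})\ge\eta_{v,a}$. This gives
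$$2\|\varphi\|=-2\chi(F)\ \ge\ \sum_v(3n_v+t_v-4)+\sum_ap_a-3n-2m\ =\ w-4.$$
So \eqref{eq:three} holds, and Theorem~\ref{thm:graph} is proved.\qed

\end{document}
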